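# The Γ-reduction and the core in smooth families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Campana–Claudon conjecture that the Γ-dimension is constant in smooth Kähler families when the fundamental group is linear over ℂ, or more generally an iterated extension of such groups. On the way we show that fibrations onto projective varieties of general type persist under deformation. In contrast, we disprove Campana's conjecture that specialness is deformation invariant.

## 1. Introduction

A *family* is a proper holomorphic submersion $\pi:\mathcal X\to\Delta$ onto a disc whose fibres $X_t$ are connected and Kähler. We put $\Gamma=\pi_1(\mathcal X)=\pi_1(X_t)$.

Let $X$ be a compact Kähler manifold and $N\triangleleft\pi_1(X)$, and let $X^N$ be the cover with fundamental group $N$. Write $\gamma d(X,N)$ for the codimension of the largest connected compact analytic subset of $X^N$ through a very general point. The *Γ-dimension* is $\gamma d(X)=\gamma d(X,\{1\})$. The fundamental group is *big* if $\gamma d(X)=\dim X$.

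Kollár [Ko95, §18.4] asked how these compact subsets vary in families.

**Conjecture 1** (Campana–Claudon [Cla, Conjecture 2]). In a family, $\gamma d(X_t)$ is constant.

This contains the conjecture of de Oliveira, Katzarkov and Ramachandran [dOKR] that bigness of the fundamental group is open. Campana made a parallel conjecture for his other canonical fibration, the core.

**Conjecture 2** (Campana [Ca04b, Conjectures 8.1 and 8.2]). Specialness, and more generally the dimension of the core, is deformation invariant.

### Previous results

Claudon [Cla] proved Conjecture 1 for surfaces, using a theorem of Siu [Siu], and for threefolds not of general type. In arbitrary dimension, the best results I know are those of Deng, Mese and Wang [DMW]:

- Conjecture 1 holds if $\Gamma$ has a reductive representation with finite kernel that is rigid and integral.
- For projective families with linear $\Gamma$, the function $\gamma d(X_t)$ is lower semicontinuous.
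- For projective families, if $X_0$ has a big linear representation, then $\pi_1(X_t)$ is big for small $t$.

Conjecture 2 is known in dimension at most two [Ca04b].

### New results

**Theorem A.** For every family there is a finitely generated normal subgroup $M\triangleleft\Gamma$ such that

1. every finite-dimensional complex representation of $M$ has finite image;
2. $\gamma d(X_t,M)$ is independent of $t$.

**Corollary.**

(a) Conjecture 1 holds if every infinite finitely generated normal subgroup of $\Gamma$ has a finite-dimensional complex representation with infinite image. In particular, it holds if $\Gamma$ is linear over ℂ, or an iterated extension of such groups, or virtually solvable.

(b) For arbitrary $\Gamma$, every $\rho:\Gamma\to GL_n(\mathbb C)$ and all $s,t\in\Delta$, we have $\gamma d(X_t)\ge\gamma d(X_s,\ker\rho)$. Thus if one fibre has a big linear representation, every fibre has big fundamental group.

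*Proof.* If $N'\subset N$, then $\gamma d(X,N')\ge\gamma d(X,N)$, with equality when the index is finite. Under the hypothesis of (a), $M$ is finite, so $\gamma d(X_t)=\gamma d(X_t,M)$.

Consider the stronger property that *every* infinite finitely generated subgroup has a representation with infinite image. It holds for linear groups and for abelian groups. It passes to extensions, because representations can be induced from subgroups of finite index. This gives the examples in (a).

In (b), the group $\rho(M)$ is finite, so
$$\gamma d(X_s,\ker\rho)\le\gamma d(X_s,M\cap\ker\rho)=\gamma d(X_s,M)=\gamma d(X_t,M)\le\gamma d(X_t).\qquad\blacksquare$$

I do not prove Conjecture 1 for groups that fail the hypothesis of (a).

A *box* in a complex manifold is an open subset together with a proper holomorphic submersion onto a ball, with connected fibres. A singular variety is called of general type if a desingularization is.

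**Theorem B.** Let $p:\mathcal U\to B$ be a proper holomorphic submersion onto a ball, with connected Kähler central fibre $X$. Let $f:X\to Y$ be a surjective holomorphic map with connected fibres onto a normal projective variety of general type. Then a general fibre of $f$ is a fibre of a box in $\mathcal U$.

So the general fibres of $f$ deform to all nearby fibres of $p$. This was known when $Y$ is a curve [Siu], for fibrations of Albanese general type [Cat], and for stable fibrations over stable bases [Pat]. Theorem B puts no condition on the fibres of $f$ or on the singularities of $Y$.

**Theorem C.** There is a smooth projective family of threefolds in which $X_t$ is special for every $t\neq0$ and $X_0$ is not special. Hence Conjecture 2 is false, in the lowest possible dimension.

### Method

The starting point is the idea by which Fu and Wu [FW] proved that Kähler hyperbolicity is open. A subspace of cohomology defined by the universal cover is monodromy invariant. Deligne's semisimplicity theorem gives a flat projector onto it, and the theorem of the fixed part controls the Hodge components of that projector. The pure-type parts of the subspace therefore cannot jump.

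We apply this to the subspace $\operatorname{Hom}(N,\mathbb R)\subset H^1(F,\mathbb R)$, where $F$ is a maximal compact subvariety of $X^N$. The required global monodromy comes from moving $F$ inside $X$. This handles abelian quotients of $N$, while Theorem B handles semisimple quotients. Iterating the two steps proves Theorem A.

Some such input is necessary, because $\gamma d(X_t,N)$ can jump for an arbitrary $N$. For example, deform a product $E\times E'$ of elliptic curves to a simple abelian surface and take $N=\pi_1(E)$.

Theorem C is an independent explicit construction.

## 2. Quoted results

**(R1) The Γ-reduction** ([Ca94]; see also [Ko95], [CCE, §2.1]). Let $X$ be compact Kähler, $N\triangleleft\pi_1(X)$, and $q:X^N\to X$ the cover. There is a meromorphic map $f:X\dashrightarrow Y$ to a compact manifold with the following properties.

- It restricts to a proper submersion $X^\circ\to Y^\circ$ with connected fibres between dense Zariski open sets.
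- The connected components of the fibres of $q^{-1}(X^\circ)\to Y^\circ$ are compact. We call them *$N$-leaves*.
- If $q(x)$ is very general, the leaf through $x$ contains every connected compact analytic subset through $x$.

**(R2) Semisimple representations** [CCE, Théorème 1]. Let $F$ be compact Kähler. Let $\rho$ be a complex linear representation of $\pi_1(F)$ whose image is torsion-free and Zariski dense in a semisimple group. Then there is a holomorphic surjection $\phi:F\to Y$ with connected fibres onto a normal projective variety of general type. A holomorphic map $Z\to F$ from a connected compact manifold is contracted by $\phi$ if and only if $\rho(\pi_1Z)$ is finite.

**(R3) Semisimplicity and fixed part** ([De71, §4], [Sch, §7], [De87, §1]). Consider a polarized real variation of Hodge structure, with an underlying lattice, on a Zariski open subset of a compact Kähler manifold. Its monodromy on a fibre $V$ is semisimple. The monodromy-invariant endomorphisms form a Hodge substructure of $\operatorname{End}(V)$.

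**(R4) Local invariant cycles** [Cle]. In a semistable Kähler degeneration $Z\to\mathbb D$, every monodromy-invariant class on a smooth fibre extends to $Z$.

**(R5) Direct images** ([Ta], [MT]). Let $f:X\to Y$ be a holomorphic surjection with connected fibres from a compact Kähler manifold to a projective manifold. Then each $R^jf_*\omega_{X/Y}$ is torsion-free and weakly positive. In particular, each of its torsion-free quotients has pseudoeffective determinant.

## 3. Classes coming from the cover

**Proposition 1.** Let $X$ be compact Kähler, $N\triangleleft\pi_1(X)$, and $F\subset X^N$ an $N$-leaf. The image of
$$\operatorname{Hom}(N,\mathbb R)=H^1(X^N,\mathbb R)\longrightarrow V:=H^1(F,\mathbb R)$$
is a Hodge substructure.

For fibrations over a projective base, a statement of this kind is proved by Jiang and Li [JL] using Saito's decomposition theorem. We give a direct proof in the generality we need.

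*Proof.* We may assume $m=\dim F\ge1$. Fix a Kähler form $\omega$ on $X$, and use the same letter for its pullbacks. Put $\hat X^\circ=q^{-1}(X^\circ)$. The leaves are the fibres of a proper submersion $\hat f:\hat X^\circ\to\hat Y^\circ$, where $\hat Y^\circ$ is a cover of $Y^\circ$. Set
$$K=\pi_1(\hat X^\circ)\ \triangleleft\ \Pi=\pi_1(X^\circ).$$

*Step 1: $V^K$ is a Hodge substructure.* The variation $\hat f^*R^1\hat f_*\mathbb R$ is polarized by $\omega$ and equivariant under the deck group. It therefore descends to $X^\circ$, and (R3) applies to the action of $\Pi$ on $V$.

Since $K$ is normal, the $K$-invariants of an irreducible $\Pi$-module are zero or everything. So $V^K$ is a sum of isotypic components. The flat projector $P$ onto it is thus a central idempotent of $\mathcal E=\operatorname{End}_\Pi(V)$.

By (R3), the circle action defining the Hodge structure of $V$ acts on $\mathcal E$ by conjugation. The circle is connected and $\mathcal E$ has finitely many central idempotents, so it fixes $P$. Hence $P$ has type $(0,0)$.

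*Step 2: the image equals $V^K$.* The image is clearly contained in $V^K$. Conversely, let
$$v\in V^K=H^0(\hat Y^\circ,R^1\hat f_*\mathbb R).$$
Up to a positive factor, the fibre integral $c\mapsto\hat f_*(c\wedge\omega^m)$ is a left inverse of $\hat f^*$ on cohomology. In particular $\hat f^*$ is injective on $H^2$. By the Leray sequence, $v$ lifts to a class $c\in H^1(\hat X^\circ,\mathbb R)$. Subtracting a pullback, we arrange that
$$\hat f_*(c\wedge\omega^m)=0.\tag{1}$$

To extend $c$ to $X^N$, it suffices to show that $c$ vanishes on the meridian of each divisor in $X^N\setminus\hat X^\circ$. Let $\iota:\mathbb D\to X^N$ be a small disc transverse to such a divisor, with $\iota(\mathbb D^*)\subset\hat X^\circ$. Consider
$$Z^*=\{(u,x)\in\mathbb D^*\times\hat X^\circ:\ \hat f(x)=\hat f(\iota(u))\}.$$
This is a smooth proper family over $\mathbb D^*$ with the section $u\mapsto(u,\iota(u))$. It is a finite étale cover of the analogous family in $\mathbb D^*\times X^\circ$. The closure of that family in $\mathbb D\times X$ is analytic, because $f$ is meromorphic.

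Extend the finite cover over the normalization of this closure, and apply semistable reduction. After a base change $u\mapsto u^k$ and shrinking the disc, $Z^*$ extends to a semistable Kähler degeneration $g:Z\to\mathbb D$ with a holomorphic map $Z\to X$. The section extends by properness.

By (R4), some $c_0\in H^1(Z,\mathbb R)$ agrees with $c$ on a smooth fibre. Thus on $Z^*$,
$$c=c_0+r\,g^*[d\theta]\qquad\text{for some } r\in\mathbb R,$$
where $d\theta$ is the angular form. Multiply by $\omega^m$ and integrate over $g^{-1}(\{|u|=\varepsilon\})$. The left side gives $0$ by (1). The term $c_0$ gives $0$ by Stokes' theorem, since $\omega$ extends to $Z$. Hence $r=0$.

So $c=c_0$ on $Z^*$. This class vanishes on the loop traced by the section, since that loop bounds a disc in $Z$. The loop maps to $k$ times the meridian, so $c$ vanishes on the meridian. ∎

## 4. Proof of Theorem B

We need strict negativity of the tangent sheaf with respect to a polarization that is only nef and big. The proof uses the Monge–Ampère method of Enoki [En] and Guenancia [Gu].

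**Lemma 2.** Let $Y$ be a projective manifold of general type and dimension $d\geq1$, and let $H$ be a nef and big divisor. Every nonzero coherent subsheaf $\mathcal G\subset T_Y$ satisfies $c_1(\mathcal G)\cdot H^{d-1}<0$.

*Proof.* We may assume that $\mathcal G$ is saturated. Write $kK_Y=A+D$ with $A$ ample and $D=\operatorname{div}\sigma$ effective. Choose:

- a Kähler form $\eta\in c_1(A)/k$;
- a metric on $\mathcal O(D)$ with Chern form $\theta$ and $|\sigma|\le1$;
- a volume form $\Omega$ with $-\operatorname{Ric}\Omega=\eta+\theta/k$.

Here Ricci forms are normalized to represent $c_1(Y)$. For $0\le\delta\le1$, let $h_\delta\eta^d$ be the probability measure proportional to $(|\sigma|^2+\delta)^{1/k}\Omega$.

Fix a Kähler class $\beta$. For $\delta>0$, Yau's theorem [Yau] gives a Kähler form $\omega_\delta\in\beta$ with $\omega_\delta^d=(\beta^d)\,h_\delta\eta^d$. Put $\chi_\delta=\delta/(|\sigma|^2+\delta)$. Since $dd^c\log(|\sigma|^2+\delta)\ge-(1-\chi_\delta)\theta$, we have
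$$-\operatorname{Ric}\omega_\delta\ \ge\ \eta+\chi_\delta\theta/k\ \ge\ \eta-C\chi_\delta\eta$$
for a fixed $C>0$.

The Chern–Weil inequality for subsheaves reads
$$d\,c_1(\mathcal G)\cdot\beta^{d-1}\le\int_Y\operatorname{tr}_{\omega_\delta}\big(\operatorname{Ric}\omega_\delta|_{\mathcal G}\big)\,\omega_\delta^d .$$
The $\omega_\delta$-trace of $\eta|_{\mathcal G}$ lies between $1/\operatorname{tr}_\eta\omega_\delta$ and $\operatorname{tr}_{\omega_\delta}\eta$. Therefore
$$-d\,c_1(\mathcal G)\cdot\beta^{d-1}\ \ge\ \int_Y\frac{\omega_\delta^d}{\operatorname{tr}_\eta\omega_\delta}\ -\ Cd\int_Y\chi_\delta\,\eta\wedge\omega_\delta^{d-1}.\tag{2}$$

The last integral tends to $0$ as $\delta\to0$. Indeed, the $h_\delta$ are uniformly bounded, so by Yau's $C^0$-estimate the normalized potentials of the $\omega_\delta$ are uniformly bounded. The function $\psi=\log|\sigma|^2$ is quasi-plurisubharmonic. The Chern–Levine–Nirenberg inequality thus bounds $\int|\psi|\,\eta\wedge\omega_\delta^{d-1}$ independently of $\delta$. Finally, $\chi_\delta\le\sqrt\delta+|\psi|/|\log\sqrt\delta|$.

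By Cauchy–Schwarz, the first integral in (2) is at least
$$\frac{(\beta^d)\left(\int_Y\sqrt{h_\delta}\,\eta^d\right)^2}{d\,\beta\cdot[\eta]^{d-1}}.$$
Letting $\delta\to0$ gives
$$-c_1(\mathcal G)\cdot\beta^{d-1}\ \ge\ c\,\frac{\beta^d}{\beta\cdot[\eta]^{d-1}},\qquad c=\frac1{d^2}\Big(\int_Y\sqrt{h_0}\,\eta^d\Big)^2>0 .$$
The constant $c$ does not depend on $\beta$. Now let $\beta\to c_1(H)$. ∎

Let $f:X\to Y$ be as in Theorem B. Put $d=\dim Y$, which we may assume positive, and $m=\dim X-d$.

**Lemma 3.** There is a Zariski open set $Y^1\subset Y_{\rm reg}$, whose complement in $Y$ has codimension at least two, such that $\mathcal R=R^1f_*\mathcal O_X|_{Y^1}$ is locally free and $H^0(Y^1,T_Y\otimes\mathcal R)=0$.

*Proof.* Choose a projective resolution $\nu:Y'\to Y$ and a smooth Kähler model $f':X'\to Y'$ of $f$, both unchanged over $Y_{\rm reg}$. Let $Y^1\subset Y_{\rm reg}$ be the locus where all the $R^jf'_*\omega_{X'/Y'}$ are locally free. By (R5) and normality, its complement has codimension at least two.

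Put $\mathcal H=R^{m-1}f'_*\omega_{X'/Y'}$. Relative duality [RRV] gives $\mathcal R\cong\mathcal H^\vee$ on $Y^1$.

A nonzero section of $T_Y\otimes\mathcal R$ is thus a nonzero map $\mathcal H\to T_Y$ on $Y^1$. Since $T_Y$ is reflexive, it extends to a map $\nu_*\mathcal H\to T_Y$ on $Y$, so it is algebraic. It therefore gives a nonzero map $\mathcal H\to T_{Y'}(E)$ for some effective $\nu$-exceptional divisor $E$.

Write the image as $\mathcal G(E)$, and let $H$ be the pullback of an ample divisor on $Y$. By (R5), $c_1(\mathcal G(E))\cdot H^{d-1}\ge0$. Since $E\cdot H^{d-1}=0$, this contradicts Lemma 2. ∎

*Proof of Theorem B.* We use the standard obstruction calculus for deforming a map; compare [Ran]. Let $t_1,\dots,t_b$ be coordinates on $B$ and let $\mathfrak m$ be the ideal of the origin. On $Y^1$ define sheaves of rings
$$\mathcal A_k=f_*\big(\mathcal O_{\mathcal U}/\mathfrak m^{k+1}\mathcal O_{\mathcal U}\big).$$
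This uses only the continuous map $f$, and $\mathcal A_0=\mathcal O_{Y^1}$. For $k\ge1$ there are exact sequences
$$0\to\mathcal O_{Y^1}\otimes\mathfrak m^k/\mathfrak m^{k+1}\to\mathcal A_k\to\mathcal A_{k-1}\xrightarrow{\ \partial_k\ }\mathcal R\otimes\mathfrak m^k/\mathfrak m^{k+1}.$$

The map $\partial_k$ sends a function to the Čech cocycle $(a_i-a_j)$ formed from its local lifts. It is $\mathcal O_{B,0}$-linear. It is a derivation, because
$$a_ia'_i-a_ja'_j=a_i(a'_i-a'_j)+a'_j(a_i-a_j).$$

We show by induction that $\partial_k=0$. Suppose $\partial_j=0$ for $j<k$. Then $\mathcal A_{k-1}$ surjects onto $\mathcal O_{Y^1}$ and is filtered with quotients $\mathcal O_{Y^1}\otimes\mathfrak m^j/\mathfrak m^{j+1}$ for $j<k$. Each quotient is spanned by monomials in the $t_i$ times lifts of functions. So the kernel of $\mathcal A_{k-1}\to\mathcal O_{Y^1}$ is $\mathfrak m\mathcal A_{k-1}$, and $\partial_k$ kills it.

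Thus $\partial_k$ descends to a $\mathbb C$-derivation of $\mathcal O_{Y^1}$ with values in a locally free sheaf. This is a section of $T_Y\otimes\mathcal R\otimes\mathfrak m^k/\mathfrak m^{k+1}$ over $Y^1$, and it vanishes by Lemma 3.

Now let $\Phi=f^{-1}(y)$, where $y\in Y^1$ is a regular value. Local coordinates $z_1,\dots,z_d$ centred at $y$ lift compatibly to all the stalks $\mathcal A_{k,y}$. Together with the $t_i$, they give $d+b$ formal functions along $\Phi$ whose differentials trivialize its conormal bundle in $\mathcal U$. These functions make the formal neighbourhood of $\Phi$ into a flat formal family of compact subspaces of $\mathcal U$ over $\mathbb C[[z,t]]$.

Let $\mathcal D$ be the Douady space of $\mathcal U$. The classifying homomorphism
$$\hat{\mathcal O}_{\mathcal D,[\Phi]}\to\mathbb C[[z,t]]$$
is bijective on tangent spaces, as $H^0(\Phi,N_{\Phi/\mathcal U})=\mathbb C^{d+b}$. It is therefore surjective. Since the source has embedding dimension $d+b$, it is an isomorphism.

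So $\mathcal D$ is smooth at $[\Phi]$. The map from the universal family to $\mathcal U$ is locally biholomorphic along $\Phi$ and injective on $\Phi$. Hence it is biholomorphic on a neighbourhood of $\Phi$, and this gives the box. ∎

## 5. Proof of Theorem A

For $N\triangleleft\Gamma$, let $\mathcal X^N\to\mathcal X$ be the corresponding cover. Let
$$e_N(t)=\dim X_t-\gamma d(X_t,N)$$
be the dimension of the $N$-leaves of $X_t$. Every connected compact analytic subset of $\mathcal X^N$ lies in a single $X_t^N$.

The next lemma is the usual cycle-space argument of [Ca94].

**Lemma 4.** If $\mathcal X^N$ contains a box with fibres of dimension $e$, then $e_N(t)\ge e$ for every $t\in\Delta$.

*Proof.* Let $T$ be an irreducible component of the Barlet space of compact $e$-cycles of $\mathcal X^N$ that contains the fibres of the box. The cycles in $T$ are homologous. They are connected, being limits of irreducible cycles.

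By Kodaira–Spencer stability and a partition of unity on $\Delta$, choose Kähler forms $\omega_t$ on $X_t$ depending smoothly on $t$. The volume of a cycle of $T$ lying in $X_t^N$ depends only on $[\omega_t]$. It is therefore bounded over compact subsets of $\Delta$.

Over such subsets the covers $X_t^N$ have uniformly bounded geometry. Lelong's local lower bound for volume then bounds the diameters of these connected cycles. By Bishop's theorem, the cycles of $T$ meeting a given compact set form a compact set.

So the incidence variety of $T$ is proper over $\mathcal X^N$. Its image is analytic and contains the box, hence equals $\mathcal X^N$. Thus every point of every $X_t^N$ lies on a compact analytic subset of pure dimension $e$. ∎

Call $N$ *stable* if, for every $t$, some box in $\mathcal X^N$ meets $X_t^N$ and has fibres of dimension $e_N(t)$. By Lemma 4, $e_N$ is then constant. Call a box with fibres of this dimension *maximal*. By (R1), the fibre of a maximal box through a very general point of any $X_t^N$ is an $N$-leaf.

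**Lemma 5.** Let $N$ be stable. The image $M\subset N$ of the fundamental group of an $N$-leaf is finitely generated, normal in $\Gamma$, and independent of $t$. If $M'\triangleleft\Gamma$ has finite index in $M$, then $M'$ is stable and $e_{M'}=e_N$. Moreover, the fundamental groups of the $M'$-leaves surject onto $M'$.

*Proof.* Fix $t$ and use the notation of (R1). The fundamental group of a fibre of $X^\circ\to Y^\circ$ has normal image in $\pi_1(X^\circ)$, hence in its quotient $\Gamma$. The group $M$ is the intersection of this image with $N$, so it is normal. It is finitely generated because leaves are compact. The fibres of a maximal box are isotopic, so $M$ is locally constant in $t$.

A connected component of the preimage of a maximal box in $\mathcal X^{M'}$ is a finite cover of that box. It is again a box, and the fundamental groups of its fibres surject onto $M'$. Thus $e_{M'}(t)\ge e_N$. The reverse inequality follows from $M'\subset N$. ∎

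The group $\Gamma$ is stable, with box $\mathcal X\to\Delta$. Choose a stable $N$ for which $e=e_N$ is minimal, and let $M$ be as in Lemma 5. Then $M$ is finitely generated, normal and stable, so $\gamma d(X_t,M)$ is constant. It remains to show that $M$ has no representation with infinite image.

Suppose that it has one. The identity component of the Zariski closure of the image has a nontrivial quotient $G$ that is either abelian or simple of adjoint type. By finite generation and Selberg's lemma, some characteristic finite-index subgroup of $M$ maps to $G$ with torsion-free, Zariski dense image. By Lemma 5 we may replace $N$ by this subgroup. We then have:

- $N$ is stable and $e_N=e$;
- the fundamental groups of the fibres of maximal boxes surject onto $N$;
- there is a homomorphism $\rho:N\to G$ with torsion-free, Zariski dense image.

Define a subgroup $L\subset N$, normal in $\Gamma$, as follows.

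- If $G$ is abelian, put $\Lambda=H_1(N,\mathbb Z)/\text{torsion}$, which is nonzero, and $L=\ker(N\to\Lambda)$.
- If $G$ is simple, put $\rho^\gamma(n)=\rho(\gamma n\gamma^{-1})$ and $L=\bigcap_{\gamma\in\Gamma}\ker\rho^\gamma$.

We show that $L$ is stable and $e_L<e$, which contradicts minimality.

Fix $t$ and a maximal box $p:\mathcal U\to B$ meeting $X_t^N$. Let $F$ be its fibre through a point whose image in $X_t$ is very general, in the sense of (R1), for both $N$ and $L$. A very general point of $F$ then has the same property. Shrink $B$ so that $F$ is the central fibre.

**Claim.** There is a nonconstant holomorphic map $\phi$ from $F$ such that:

(i) a connected component $\Phi$ of a general fibre of $\phi$ is a fibre of a box in $\mathcal U$;

(ii) $\pi_1(\Phi)$ maps into $L$;

(iii) $\phi$ contracts every holomorphic map $Z\to F$ from a connected compact manifold whose fundamental group maps into $L$.

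Assume the Claim. By (i) and (ii), the box around $\Phi$ lifts to a box in $\mathcal X^L$ meeting $X_t^L$. So $e_L(t)\ge\dim\Phi$.

Conversely, take the $L$-leaf through a point lying over a very general point of $F$. It immerses into $X_t^N$, and by (R1) its image lies in $F$. By (iii) the image lies in a general fibre of $\phi$. Hence $e_L(t)=\dim\Phi<e$. Since $t$ was arbitrary, $L$ is stable with $e_L<e$, as required.

*Proof of the Claim when $G$ is abelian.* Write $F_b=p^{-1}(b)$. The space $W=\operatorname{Hom}(\Lambda,\mathbb Q)$ is a flat subspace of $H^1(F_b,\mathbb Q)$. By Proposition 1 it is a Hodge substructure whenever $F_b$ is a leaf. Such $b$ are dense in $B$, so by continuity $W$ is a Hodge substructure for all $b$.

The spaces $W_b^{1,0}=W_{\mathbb C}\cap H^{1,0}(F_b)$ therefore have constant rank and form a holomorphic vector bundle. Shrink $B$ and choose a holomorphic section of $p$. Integration from this section gives a holomorphic map $\alpha$ over $B$ from $\mathcal U$ to a family of complex tori, with
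$$\alpha_b:F_b\to A_b=(W_b^{1,0})^\vee/\Lambda .$$
The map $\alpha_b$ induces the given surjection $\pi_1(F_b)\to\Lambda$.

The dimension $r$ of $\alpha_b(F_b)$ is the largest $k$ for which $\bigwedge^{2k}W\to H^{2k}(F_b,\mathbb Q)$ is nonzero. Indeed, this map vanishes for $k>r$ by dimension. On the other hand, the $r$-th power of a Kähler class of $A_b$ has nonzero pullback, because $F_b$ is Kähler. Hence $r$ is positive and independent of $b$.

Take $\phi=\alpha_0$. The locus in $F$ where $\phi$ has rank less than $r$ has image of dimension less than $r$, so a general fibre avoids it. Near $\Phi$, the map $\alpha$ then has its maximal possible rank $r+\dim B$, hence constant rank.

By the constant rank theorem and the connectedness of $\Phi$, the map $\alpha$ is, near $\Phi$, a submersion onto a germ of a submanifold. Since $\Phi$ is compact, it is proper with connected fibres after shrinking. This proves (i).

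Statement (ii) holds because $\phi(\Phi)$ is a point. In (iii), the composite $Z\to A_0$ lifts to the universal cover of $A_0$, so it is constant.

*Proof of the Claim when $G$ is simple.* For a finite nonempty set $S\subset\Gamma$, let
$$\rho_S=(\rho^\gamma)_{\gamma\in S}:\pi_1(F)\to G^S .$$
Its image is infinite and torsion-free. Its Zariski closure surjects onto each factor, so by Goursat's lemma it is isomorphic to a product of copies of $G$. By (R2) we obtain a nonconstant map $\phi_S:F\to Y_S$ onto a normal projective variety of general type.

Choose $S$ with $\dim Y_S$ maximal, and put $\phi=\phi_S$. Statement (i) is Theorem B, and (iii) follows from (R2).

For (ii), let $\gamma\in\Gamma$. By (R2), the general fibres of $\phi_{S\cup\{\gamma\}}$ are contracted by $\phi_S$. By maximality, the two maps have the same general fibres. So $\rho^\gamma$ has finite, hence trivial, image on the fundamental group of a general fibre of $\phi$.

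All fibres of $\phi$ over regular values in the smooth locus of $Y_S$ are isotopic. The conclusion therefore holds on each such fibre for all $\gamma$ simultaneously. This proves (ii), the Claim, and Theorem A. ∎

## 6. Proof of Theorem C

We use the following facts from [Ca04]. A manifold is *special* if it has no meromorphic fibration of general type onto a positive-dimensional base.

Let $f$ be a holomorphic fibration from a projective manifold to $\mathbb P^1$. Let $m_y$ be the *smallest* multiplicity of a component of the fibre over $y$. Then $f$ is of general type if and only if
$$\sum_y\Big(1-\frac1{m_y}\Big)>2.\tag{3}$$
Note that $m_y=1$ if and only if $f$ has a local holomorphic section at $y$.

K3 surfaces are special [Ca04, Theorem 5.1]. If the general fibres of $f$ are special, then every fibration of general type on the same manifold factors through $f$ [Ca04, Theorem 2.7]. Hence *a K3 fibration over $\mathbb P^1$ has special total space if and only if (3) fails.*

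Non-special threefolds fibred in K3 surfaces without divisible fibres were constructed in [BCJW]; see [Ja] for diagonal Calabi–Yau examples. We make the numbers $m_y$ jump while the total space stays smooth.

### A pencil of quartics

Let $g$ act on $\mathbb C^4$, and on $\mathbb P^3$, by $x_j\mapsto i^jx_j$ for $j=0,1,2,3$. Its fixed points in $\mathbb P^3$ are the four coordinate points. Put
$$P_t=x_0^2x_2x_3+x_1^2x_3x_0+x_2^2x_0x_1+x_3^2x_1x_2+t\,x_0^3x_1 .$$
Then $P_t(gx)=iP_t(x)$.

The singular points of $\{P_0=0\}$ are exactly the four coordinate points. They are visibly singular. For the converse, call the four monomials of $P_0$, in order, $w_0,\dots,w_3$. With indices mod 4,
$$x_j\partial_jP_0=2w_j+w_{j+1}+w_{j+2}.$$
This circulant system has eigenvalues $4$, $2$ and $1\pm i$. So all $w_j$ vanish at a singular point, which forces at least two coordinates to vanish. By cyclic symmetry there are two cases:

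- if $x_0=x_1=0$, then $\partial_1P_0=x_3^2x_2$;
- if $x_0=x_2=0$, then $\partial_0P_0=x_1^2x_3$.

In both cases a third coordinate vanishes.

Let $Q=\sum c_jx_j^4$ with general nonzero $c_j$. The form $Q$ is $g$-invariant and does not vanish at the coordinate points. By Bertini's theorem, $\{P_0=Q=0\}$ is a smooth complete intersection. So for small $t$ the total space of the pencil,
$$V_t=\{(x,z)\in\mathbb P^3\times\mathbb P^1:\ P_t(x)=zQ(x)\},$$
is smooth. Its fibre over $z=\infty$ is the smooth quartic $\{Q=0\}$.

### The family

Choose $a\ne0$ such that the four quartics $\{P_0=zQ\}$ with $z^4=a$ are smooth. Let $C$ be the smooth projective model of the curve $z^4=y^5+a$.

The map $z:C\to\mathbb P^1$ is branched only over $z^4=a$ and $z=\infty$. Over these points $V_t\to\mathbb P^1$ is smooth for small $t$. Hence the threefolds
$$W_t=V_t\times_{\mathbb P^1}C$$
form a smooth projective family $\mathcal W$ over a small disc $\Delta$.

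The group $\mathbb Z/4$ acts on $\mathcal W$ over $\Delta$ by $(x,y,z)\mapsto(gx,y,iz)$. The action is free where $z\ne0,\infty$.

The construction is algebraic in $t$. By linearizing the stabilizers, one sees that $\mathcal W/(\mathbb Z/4)$ is étale-locally the product of a three-dimensional quotient singularity with the $t$-line. A resolution that commutes with smooth morphisms [Ko07, Theorem 3.36] therefore gives a smooth projective family $\mathcal X\to\Delta$, in which $X_t$ resolves $W_t/(\mathbb Z/4)$.

The function $y$ defines a K3 fibration $f_t:X_t\to\mathbb P^1$.

### The multiplicities

Let $\Sigma$ be the set of five roots of $y^5+a$. For $y\notin\Sigma\cup\{\infty\}$, the fibre of $f_t$ is a member of the pencil. It is smooth along the base curve of the pencil, so $m_y=1$.

Let $y\in\Sigma$. Then $z$ is a local coordinate on $C$ above $y$, and $z^4$ is a local coordinate on $\mathbb P^1$ at $y$. Over the punctured disc, $W_t$ is the pullback of $X_t$ under $z\mapsto z^4$. By properness, local sections of $f_t$ at $y$ thus correspond to holomorphic germs $z\mapsto x(z)\in\mathbb P^3$ satisfying
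$$P_t(x(z))=z\,Q(x(z)),\qquad x(iz)=g\,x(z).\tag{4}$$

*Case $t=0$.* Suppose (4) has a solution. The second equation makes $x(0)$ a coordinate point. There $P_0$ vanishes to order two, while $Q\neq0$. So the left side of the first equation is $O(z^2)$, whereas the right side has a simple zero. This is impossible.

Hence $m_y\ge2$ at all five points of $\Sigma$. The sum in (3) is at least $5/2$, so $X_0$ is not special.

*Case $t\ne0$.* Take $x=[1:u:0:0]$. The first equation in (4) becomes
$$z=\frac{tu}{c_0+c_1u^4}.$$
This has a local holomorphic inverse $u(z)$, and $u(iz)=iu(z)$. So (4) has a solution, and $m_y=1$ on $\Sigma$.

Only $y=\infty$ can now contribute to the sum in (3), which is therefore less than $1$. Hence $X_t$ is special. ∎

## References

[BCJW] F. Bartsch, F. Campana, A. Javanpeykar, O. Wittenberg, *The Weakly Special Conjecture contradicts orbifold Mordell, and hence the abc conjecture*, arXiv:2410.06643.

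[Ca94] F. Campana, *Remarques sur le revêtement universel des variétés kählériennes compactes*, Bull. Soc. Math. France 122 (1994).

[Ca04] F. Campana, *Orbifolds, special varieties and classification theory*, Ann. Inst. Fourier 54 (2004).

[Ca04b] F. Campana, *Orbifoldes, variétés spéciales et classification des variétés kählériennes compactes*, arXiv:math/0402242.

[CCE] F. Campana, B. Claudon, P. Eyssidieux, *Représentations linéaires des groupes kählériens : factorisations et conjecture de Shafarevich linéaire*, Compos. Math. 151 (2015).

[Cat] F. Catanese, *Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations*, Invent. Math. 104 (1991).

[Cla] B. Claudon, *Invariance de la Γ-dimension pour certaines familles kählériennes de dimension 3*, Math. Z. 266 (2010).

[Cle] C. H. Clemens, *Degeneration of Kähler manifolds*, Duke Math. J. 44 (1977).

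[De71] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[De87] P. Deligne, *Un théorème de finitude pour la monodromie*, Progr. Math. 67 (1987).

[DMW] Y. Deng, C. Mese, B. Wang, *Deformation openness of big fundamental groups and applications*, arXiv:2412.08636.

[dOKR] B. de Oliveira, L. Katzarkov, M. Ramachandran, *Deformations of large fundamental groups*, Geom. Funct. Anal. 12 (2002).

[En] I. Enoki, *Stability and negativity for tangent sheaves of minimal Kähler spaces*, Lecture Notes in Math. 1339 (1988).

[FW] J. Fu, J. Wu, *Deformations of Kähler and balanced hyperbolicity*, arXiv:2609.04816.

[Gu] H. Guenancia, *Semistability of the tangent sheaf of singular varieties*, Algebr. Geom. 3 (2016).

[Ja] A. Javanpeykar, *Calabi–Yau fibrations and orbifold Mordell*, arXiv:2611.27727.

[JL] T. Jiang, J. Li, *Projective realizations of Kähler groups*, arXiv:2611.39577.

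[Ko95] J. Kollár, *Shafarevich Maps and Automorphic Forms*, Princeton Univ. Press, 1995.

[Ko07] J. Kollár, *Lectures on Resolution of Singularities*, Princeton Univ. Press, 2007.

[MT] C. Mourougane, S. Takayama, *Extension of twisted Hodge metrics for Kähler morphisms*, J. Differential Geom. 83 (2009).

[Pat] Zs. Patakfalvi, *Fibered stable varieties*, arXiv:1208.1787.

[Ran] Z. Ran, *Stability of certain holomorphic maps*, J. Differential Geom. 34 (1991).

[RRV] J.-P. Ramis, G. Ruget, J.-L. Verdier, *Dualité relative en géométrie analytique complexe*, Invent. Math. 13 (1971).

[Sch] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[Siu] Y.-T. Siu, *Strong rigidity for Kähler manifolds and the construction of bounded holomorphic functions*, Progr. Math. 67 (1987).

[Ta] K. Takegoshi, *Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper Kähler morphisms*, Math. Ann. 303 (1995).

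[Yau] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978).
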